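\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}

\def\sd{{\rm sd}}
\def\vc{{\rm vc}}
\def\IG{{\rm IG}}
\def\bg{{\bf g}}
\def\bv{{\bf v}}
\def\bw{{\bf w}}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\eps{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}

\title{Integrality gaps for Vertex Cover against all local $\ell_1$ inequalities\\ and the Sherali--Adams SDP hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hatami, Magen and Markakis proved that the standard semidefinite program for {\sc Vertex Cover} has integrality gap $2-o(1)$ in the presence of the pentagonal inequalities. We show that, for every fixed $k$, the gap is at least $2-O(\sqrt{\log\log n/\log n})$ after simultaneously adding every $\ell_1$ inequality on $k$ points, $k$ levels of the Sherali--Adams hierarchy, and all gap inequalities, which include the hypermetric ones. In particular, the Sherali--Adams SDP has gap $2-o(1)$ on Frankl--R\"odl graphs at every constant level, as conjectured by Benabbas, Chan, Georgiou and Magen. A second construction keeps the gap at $2-o(1)$ against $o(\log n/\log\log n)$ levels and all $\ell_1$ inequalities on $L=n^{o(1/\log\log n)}$ points, even if the whole solution must embed into $\ell_1$ with distortion $1+1/L$. In contrast, distortion $1+n^{-c}$ bounds the gap away from $2$, for every fixed $c>0$.
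\end{abstract}

\section{Introduction}

Let $\vc(G)$ be the least number of vertices that meet all edges of a graph $G=(V,E)$. A maximal matching approximates $\vc(G)$ within a factor of $2$, and a recent preprint \cite{OpenAI} proves that every smaller constant factor is NP-hard. This leaves the size of the $o(1)$ term in an approximation ratio $2-o(1)$. Karakostas \cite{Kar} obtained $2-\Omega(1/\sqrt{\log n})$ on $n$-vertex graphs by strengthening the standard semidefinite relaxation
\begin{equation}\label{SDP}
\begin{array}{cll}
{\bf Min} & \sum_{u\in V}(1+\bv_0\cdot\bv_u)/2\\
{\rm s.t.} & (\bv_u-\bv_0)\cdot(\bv_v-\bv_0)=0 &\quad \forall\ uv\in E\\
& \|\bv_i\|=1 &\quad \forall\ i\in\{0\}\cup V.
\end{array}
\end{equation}

In an integral solution, the squared distances between the points $\pm\bv_i$ form an $\ell_1$ metric. Hence any inequality valid for $\ell_1$ may be added to SDP (\ref{SDP}); Karakostas adds the triangle inequalities. An integrality gap of $2-o(1)$ was shown for SDP (\ref{SDP}) by Kleinberg and Goemans \cite{KG}, and for a version with triangle inequalities by Charikar \cite{Char}. Hatami, Magen and Markakis \cite{HMM} extended this to Karakostas' program and to the pentagonal inequalities, which involve five points. The published version of their paper gives the rate $2-O(\sqrt{\log\log n/\log n})$. They asked about inequalities on more points, and conjectured that the gap survives all hypermetric inequalities.

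Georgiou, Magen and Tourlakis proved that conjecture \cite{GMT08,GMT09}. Hypermetric inequalities, however, fail to characterize $\ell_1$ metrics already on seven points \cite{DL}. To obtain all $\ell_1$ inequalities of bounded support one can use the Sherali--Adams SDP hierarchy. Benabbas, Chan, Georgiou and Magen \cite{BCGM} proved a gap of $2-\eps$ at its sixth level, using Frankl--R\"odl graphs, and conjectured that this extends to every constant level (see also \cite{KOTZ}). Gaps of $2-\eps$ are also known for $\Omega(\sqrt{\log n/\log\log n})$ rounds of the Lov\'asz--Schrijver SDP hierarchy \cite{GMPT} and for $n^{\Omega(1)}$ levels of the Sherali--Adams linear program \cite{CMM}. Assuming ${\rm P}\ne{\rm NP}$, the theorem of \cite{OpenAI} implies a gap tending to $2$ for every polynomial time relaxation. It gives no rate, and it does not cover intractable constraints.

\paragraph{A common strengthening}
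Put $\bz_u=(\bv_0-\bv_u)/2$. In an integral solution this vector indicates that $u$ is outside the cover. For integers $1\le k\le L$, let ${\rm SDP}(k,L)$ be SDP (\ref{SDP}) together with the following constraints.
\begin{itemize}
\item[(C1)] For every $S\subseteq V$ with $|S|\le L$ there is a probability distribution $\mu_S$ on independent sets $I\subseteq S$ such that $\Pr[u,v\in I]=\bz_u\cdot\bz_v$ for all $u,v\in S$, including $u=v$.
\item[(C2)] These distributions can be chosen so that $\mu_{S'}$ is the marginal of $\mu_S$ whenever $S'\subseteq S$ and $|S|\le k$.
\item[(C3)] For all integers $b_i$, $i\in\{0\}\cup V$,
\[
\Big\|\sum_i b_i\bv_i\Big\|^2\ \ge\ \min_{x_i\in\{-1,1\}}\Big(\sum_i b_ix_i\Big)^2 .
\]
\item[(C4)] The space $(\{\bv_i:i\in\{0\}\cup V\},\|\cdot\|^2)$ embeds into $\ell_1$ with distortion at most $1+1/L$.
\end{itemize}
Integral solutions satisfy all four. Constraint (C1) realizes $\bv_0$ and any $L$ other vectors as $\pm1$ random variables, so it implies every $\ell_1$ inequality on $L$ of the points $\pm\bv_i$. Thus $L=3$ already gives Karakostas' constraints, and $L=5$ gives the pentagonal ones. Constraint (C2) is level $k$ of the Sherali--Adams SDP hierarchy, up to an additive constant in the numbering of levels. The constraints (C3) are the {\sf gap inequalities} of Laurent and Poljak \cite{LP}. Those with $\sum b_i=1$ are the hypermetric inequalities $\sum_{i<j}b_ib_j\|\bv_i-\bv_j\|^2\le0$.

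Write $\sd_{k,L}(G)$ for the value of ${\rm SDP}(k,L)$. Let $\IG_{k,L}(n)$ be the largest ratio $\vc(G)/\sd_{k,L}(G)$ over graphs with at most $n$ vertices and at least one edge. Our main result is that the rate known for the pentagonal inequalities holds for all fixed $k$ and $L$. Throughout, $n\ge16$ and the constants in $O(\cdot)$ are absolute.

\begin{theorem}\label{Thm:main}
For all $1\le k\le L$,
\[
\IG_{k,L}(n)\ \ge\ 2-O\left(\big(L^3+(4k)^{3k}\big)\sqrt{\frac{\log\log n}{\log n}}\right).
\]
\end{theorem}

So no fixed level improves the $o(1)$ term of Karakostas by more than a factor of order $\sqrt{\log\log n}$. The instances are Frankl--R\"odl graphs, and the theorem establishes the gap conjectured in \cite{BCGM}, although with a different vector solution from the one proposed there.

\paragraph{Inequalities on many points}
With other graphs we get a much better dependence on $k$ and $L$.

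\begin{theorem}\label{Thm:large}
Let $1\le k\le L$, and suppose that $\xi=(k+\log L)\frac{\log\log n}{\log n}$ is at most $1/2$. Then
\[
\IG_{k,L}(n)\ \ge\ 2-O\big(\sqrt{\xi\log(1/\xi)}\big).
\]
In particular, the gap is $2-o(1)$ when $k=o(\log n/\log\log n)$ and $L=n^{o(1/\log\log n)}$.
\end{theorem}

\paragraph{Distortion and the integrality gap}
It is shown in \cite{HMM} that isometric embeddability into $\ell_1$ makes SDP (\ref{SDP}) exact, whereas any constant distortion above $1$ allows a gap of $2-o(1)$. By (C4) and Theorem~\ref{Thm:large}, this gap persists down to distortion $1+n^{-o(1/\log\log n)}$. Apart from the factor $\log\log n$ in the exponent, this is best possible.

\begin{theorem}\label{Thm:upper}
For every $c>0$ there is $\eta>0$ such that the following holds for large $n$. If a graph $G$ with at most $n$ vertices has a solution of SDP (\ref{SDP}) of value $s$ whose squared distances embed into $\ell_1$ with distortion $1+n^{-c}$, then $\vc(G)\le(2-\eta)s$.
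\end{theorem}

\paragraph{The method}
We start from a genuine random set that contains about half of the vertices and rarely contains a given edge. We then correct its second moments so that they vanish on edges. Since a local distribution can have its pair probabilities {\em raised} cheaply, the correction only has to satisfy a few crude bounds, and this leaves room to make it positive semidefinite.

Several ingredients come from earlier work. The use of tensor powers to place a minimum at the edges is due to Charikar \cite{Char}. Making an approximate Sherali--Adams solution exact by adding a little of another solution is an idea of Raghavendra and Steurer \cite{RS}; see also Khot and Saket \cite{KS}. Local distributions defined by a bounded random vector in the span of $k$ points are from \cite{BCGM}. The graphs in Theorem~\ref{Thm:large} are discrete, exact-distance versions of the Borsuk graph, whose use as an SDP gap instance appears in \cite{FLS}.

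\section{Preliminaries and notation}

Logarithms are natural, and $\alpha(G)=|V|-\vc(G)$ is the independence number. We allow distinct points of a metric space to be at distance zero. A finite metric embeds isometrically into $\ell_1$ exactly when it is a nonnegative combination of cut metrics \cite{DL}. Entrywise powers of a Gram matrix are positive semidefinite, being Gram matrices of tensor powers.

For a measure $\nu$ on the subsets of $S$ and for $T\subseteq S$, the {\sf moment} $\nu[T]$ is the measure of $\{I:I\supseteq T\}$. In particular $\nu[\emptyset]$ is the total mass. Moments determine the measure: the mass of the single set $T$ is
\begin{equation}\label{mobius}
\sum_{T\subseteq U\subseteq S}(-1)^{|U\setminus T|}\,\nu[U].
\end{equation}
A family $(\nu_S)_{|S|\le k}$ is {\sf consistent} if $\nu_S[T]$ does not depend on $S\supseteq T$. This is equivalent to the condition on marginals in (C2).

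The {\sf Frankl--R\"odl graph} $G_{m,\gamma}$ has vertex set $\{-1,1\}^m$. Two vertices are adjacent when their Hamming distance is $(1-\gamma)m$, which is assumed to be an even integer. We use the following known results.

\begin{fact}[\cite{FR,GMPT}, as stated in \cite{KOTZ}]\label{F:FR}
There is a constant $K$ such that for $\gamma\le1/4$ we have $\alpha(G_{m,\gamma})\le m(1-\gamma^2/K)^m\,2^m$.
\end{fact}

\begin{fact}[\cite{FR}; see also \cite{KL}]\label{F:cross}
There is a constant $c_0>0$ with the following property. Let $M$ be even and let $l\in[M/8,M/4]$ be an integer. If $\mathcal A,\mathcal B$ are families of $M/2$-subsets of $\{1,\dots,M\}$ with $|\mathcal A||\mathcal B|>e^{-c_0M}\binom M{M/2}^2$, then $|A\cap B|=l$ for some $A\in\mathcal A$ and $B\in\mathcal B$.
\end{fact}

\begin{fact}[{concentration of measure, \cite[Section 14.1]{Mat}}]\label{F:conc}
If two measurable subsets of the unit sphere of $\R^m$ are at Euclidean distance at least $d$, then one of them has normalized measure at most $2e^{-md^2/8}$.
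\end{fact}

\section{From almost independent random sets to SDP solutions}\label{Sec:correction}

Let $0<\sigma\le1/100$ and $\lambda=1-\sigma$. A {\sf $\sigma$-representation} of $G$ is a family of unit vectors $\bx_u$, $u\in V$, whose inner products $\rho_{uv}=\bx_u\cdot\bx_v$ equal $-\lambda$ on all edges. Fix one, and let $J=[-1,-1+2\sigma]$. A pair $uv$ is {\sf critical} if $\rho_{uv}\in J$, and a set of vertices is {\sf safe} if it contains no critical pair. Safe sets are independent.

We say that a random set $A\subseteq V$ has {\sf profile} $P:[-1,1]\to[0,1]$ if
\[
\Pr[u,v\in A]=P(\rho_{uv})\qquad\mbox{for all }u,v\in V\mbox{, including }u=v,
\]
and $P$ is nondecreasing and convex on $J$. We then write
\[
p=P(1),\qquad \theta=P(-1+2\sigma).
\]
Thus each vertex lies in $A$ with probability $p$, and each unsafe set lies in $A$ with probability at most $\theta$.

An {\sf $\eps$-repair} of $A$ on $S\subseteq V$ is a nonnegative measure $\nu_S$ on the safe subsets of $S$ such that
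\[
\big|\nu_S[T]-\Pr[T\subseteq A]\big|\le\eps\qquad\mbox{for all }T\subseteq S\mbox{ with }0\le|T|\le2 .
\]
Repairs are easy to find when consistency is not required.

\begin{lemma}\label{Lem:delete}
The set $A$ has a $2L\theta$-repair on every $S$ with $|S|\le L$.
\end{lemma}
\begin{proof}
Remove from $A\cap S$ both endpoints of every critical pair it contains, and let $\nu_S$ be the law of the result. A given vertex is removed with probability at most $L\theta$.
\end{proof}

Both lower bounds rest on the next proposition.

\begin{proposition}\label{Prop:correct}
Let $L\ge k\ge44$, let $A$ have profile $P$, and let $\eps\ge\theta$ be positive. Suppose that $A$ has an $\eps$-repair $\nu_S$ on every $S$ with $|S|\le L$, and that $(\nu_S)_{|S|\le k}$ is consistent. Then
\[
\sd_{k,L}(G)\le\big(1-p+40000L^2\eps\big)|V|.
\]
\end{proposition}

\begin{proof}
We first outline the argument. We add a polynomial $h$ of size $O(\eps)$ to the profile, so that $P+h$ vanishes on edges and is at least the pair moment of every repair. The differences are then made up by placing extra mass on sets with at most two elements. The polynomial $h$ has nonnegative coefficients, which gives positive semidefiniteness.

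\medskip\noindent{\bf The correction.}
Choose an odd integer $t\in[1/\sigma,1/\sigma+2]$ and set $r(\rho)=(\rho/\lambda)^t$. This function is increasing, and $r(-\lambda)=-1$. On $[-1,1]$ we have $|r|\le e^{t\sigma/(1-\sigma)}\le3$. Since $1-2\sigma\le(1-\sigma)^2$, we also have
\begin{equation}\label{half}
1+r(\rho)\ge1-(1-\sigma)^t\ge1/2\qquad\mbox{for }\rho\ge-1+2\sigma .
\end{equation}
On the negative numbers the inverse of $r$ is $y\mapsto-\lambda(-y)^{1/t}$, which is increasing and convex. Hence $P\circ r^{-1}$ is nondecreasing and convex on $r(J)$, an interval with $-1$ in its interior. A supporting line at $-1$ gives $a\ge0$ such that
\begin{equation}\label{tangent}
P(\rho)\ge P(-\lambda)+a\,(1+r(\rho))\qquad\mbox{for }\rho\in J .
\end{equation}
At $\rho=-1+2\sigma$, (\ref{half}) and (\ref{tangent}) give $a\le2\theta\le2\eps$. Define
\[
h=-P(-\lambda)-a(1+r)+12\eps(1+r)^2 .
\]
Recall that $0\le P(-\lambda)\le\eps$ and $-2\le1+r\le4$. Together with (\ref{half}) and (\ref{tangent}), this gives:
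\begin{itemize}
\item[(i)] $P+h$ is nonnegative on $J$ and vanishes at $-\lambda$;
\item[(ii)] $h\ge\eps$ on $[-1,1]\setminus J$, because $12y^2-2y-1\ge1$ for $y\ge1/2$;
\item[(iii)] $-2\eps\le h\le192\eps$ on $[-1,1]$;
\item[(iv)] $h=\kappa+(24\eps-a)r+12\eps r^2$, where $\kappa=12\eps-a-P(-\lambda)\ge9\eps$. So $h-9\eps$ is a polynomial in $\rho$ with nonnegative coefficients.
\end{itemize}

\medskip\noindent{\bf The vectors.}
Put
\[
\beta=200L\eps,\qquad N=200L\beta=\beta^2/\eps,\qquad D=\beta-h(1)\in[\beta/2,\beta].
\]
Let $Y$ be the symmetric matrix indexed by $\{0\}\cup V$ with entries
\[
Y_{00}=1+N,\qquad Y_{0u}=Y_{uu}=p+\beta,\qquad Y_{uv}=P(\rho_{uv})+h(\rho_{uv})\quad(u\ne v).
\]
For real numbers $c$ and $(b_u)_{u\in V}$, write $s=\sum_ub_u$ and $F(I)=c+\sum_{u\in I}b_u$. The quadratic form of $Y$ at $(c,b)$ is
\begin{align}
Q(c,b)&=\E\,F(A)^2+Nc^2+2\beta cs+\sum_{u,v\in V}b_ub_vh(\rho_{uv})+D\sum_ub_u^2\notag\\
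&\ge\E\,F(A)^2+Nc^2+2\beta cs+9\eps s^2+D\sum_ub_u^2,\label{form}
\end{align}
where the inequality uses (iv). As $Nc^2+2\beta cs+\eps s^2=(\beta c+\eps s)^2/\eps$, the matrix $Y$ is positive semidefinite.

Let $\bv_0$ and $(\bz_u)_{u\in V}$ be vectors with Gram matrix $Y/(1+N)$, and set $\bv_u=\bv_0-2\bz_u$. All $\bv_i$ are unit vectors, since $Y_{0u}=Y_{uu}$. The edge constraints hold by (i). Each vertex contributes
\[
1-\frac{p+\beta}{1+N}\le1-p+N
\]
to the objective, and $N=40000L^2\eps$. It remains to verify (C1)--(C4).

\medskip\noindent{\bf Constraints (C1) and (C2).}
Fix $S$ with $|S|\le L$, and consider the differences
\[
e_\emptyset=Y_{00}-\nu_S[\emptyset],\qquad e_u=Y_{uu}-\nu_S[\{u\}],\qquad e_{uv}=Y_{uv}-\nu_S[\{u,v\}]\quad(u\ne v).
\]
We claim that $0\le e_{uv}\le193\eps$. For a critical pair we have $\nu_S[\{u,v\}]=0$ and $P(\rho_{uv})\le\eps$, so the claim follows from (i) and (iii). For any other pair we have $|e_{uv}-h(\rho_{uv})|\le\eps$, and it follows from (ii) and (iii). Moreover, $|e_u-\beta|\le\eps$ and $e_\emptyset\ge N-\eps$.

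Let $\pi_S$ be the measure with mass
\[
e_{uv}\ \mbox{ on }\{u,v\},\qquad
e_u-\sum_{v\in S\setminus\{u\}}e_{uv}\ \mbox{ on }\{u\},\qquad
e_\emptyset-\sum_{u\in S}e_u+\sum_{\{u,v\}\subseteq S}e_{uv}\ \mbox{ on }\emptyset .
\]
These masses are nonnegative, because $\beta-\eps\ge193L\eps$ and $N-\eps\ge L(\beta+\eps)$. Edges receive no mass. The moments of $\pi_S$ are $e_\emptyset$, $e_u$ and $e_{uv}$, and zero for larger sets. Hence
\[
\mu_S=(\nu_S+\pi_S)/(1+N)
\]
is a probability distribution as required by (C1). For $|S|\le k$ the moments of $\nu_S$ do not depend on $S$, and therefore neither do those of $\pi_S$. This gives (C2).

\medskip\noindent{\bf Constraint (C3).}
This follows from (C2) and (\ref{form}) by a case analysis, which is given in Appendix~\ref{App:gap}.

\medskip\noindent{\bf Constraint (C4).}
Let $d(i,j)=\frac{1+N}4\|\bv_i-\bv_j\|^2$. Let $d'$ be the $\ell_1$ metric on $\{0\}\cup V$ obtained by adding the expected cut metric of $A$ and $\beta$ times the cut metric of each $\{u\}$, $u\in V$. Then $d(0,u)=d'(0,u)=p+\beta$. For distinct $u,v\in V$,
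\[
d'(u,v)=2p-2P(\rho_{uv})+2\beta\ge2\beta,\qquad d(u,v)=d'(u,v)-2h(\rho_{uv}).
\]
By (iii), the ratio $d/d'$ lies between $1-0.96/L$ and $1+0.01/L$. The distortion is thus at most $1+0.97/(L-0.96)\le1+1/L$.
\end{proof}

\section{Integrality gaps for the strengthened programs}

Raising $k$ or $L$ only strengthens the program. Replacing them by $\max(k,44)$ and $\max(L,44)$ affects only the constants in our bounds. In the proofs of this section we therefore assume $L\ge k\ge44$.

\subsection{The cube and Frankl--R\"odl graphs}

\begin{proposition}\label{Prop:cube}
If $G$ has a $\sigma$-representation by vectors in $\{\pm1/\sqrt m\}^m$, then
\[
\sd_{k,L}(G)\le\Big(\frac12+O\big((L^3+(4k)^{3k})\,\sigma\big)\Big)|V|.
\]
\end{proposition}

\begin{proof}
Choose a coordinate and a sign uniformly at random, and let $A$ consist of the vertices whose vectors have that sign in that coordinate. This set has profile $P(\rho)=(1+\rho)/4$, so $p=1/2$ and $\theta=\sigma/2$.

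On sets of size more than $k$ we use Lemma~\ref{Lem:delete}. To treat the smaller sets, put $\zeta=3\cdot2^k\theta$, and for $|U|\le k$ define
\[
y_U=\begin{cases}\Pr[U\subseteq A]+\zeta\,(2k)^{k-|U|}&\mbox{if $U$ is safe,}\\0&\mbox{otherwise.}\end{cases}
\]
For $|S|\le k$, let $\nu_S$ be the signed measure on subsets of $S$ with moments $y_U$. This family is consistent. By (\ref{mobius}), unsafe sets have mass zero.

Now let $T\subseteq S$ be safe, and consider its mass (\ref{mobius}). The alternating sum of $\Pr[U\subseteq A]$ over {\em all} $U$ between $T$ and $S$ is $\Pr[A\cap S=T]\ge0$. Omitting the unsafe $U$ changes this sum by at most $2^k\theta$. The terms containing $\zeta$ contribute at least
\[
\zeta\,(2k)^{k-|T|}\Big(1-\sum_{j\ge1}\binom kj(2k)^{-j}\Big)\ge\zeta\,(2-\sqrt e)\ge2^k\theta .
\]
So $\nu_S$ is nonnegative, and it is a $3(4k)^k\theta$-repair. Apply Proposition~\ref{Prop:correct} with $\eps=(3(4k)^k+2L)\theta$, and note that $L^2(4k)^k\le L^3+(4k)^{3k}$.
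\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
We may assume that $n$ is large. Let $m=\lfloor\log_2n\rfloor$. Take the least $\gamma\ge\sqrt{2K\log m/m}$ for which $(1-\gamma)m$ is an even integer. Then $\gamma=O(\sqrt{\log\log n/\log n})$, and Fact~\ref{F:FR} gives $\vc(G_{m,\gamma})\ge(1-1/m)2^m$. The vertices of $G_{m,\gamma}$, divided by $\sqrt m$, form a $2\gamma$-representation. The theorem now follows from Proposition~\ref{Prop:cube}.
\end{proof}

\subsection{The sphere and Borsuk graphs}

For a general representation we use a random halfspace whose boundary is moved away from the origin. The loss is now proportional to $\sqrt\sigma$ rather than $\sigma$, but $\theta$ decays very quickly as the boundary moves.

\begin{proposition}\label{Prop:sphere}
If $G$ has a $\sigma$-representation, then
\[
\sd_{k,L}(G)\le\Big(\frac12+O\big(\sqrt{(k+\log L)\,\sigma}\big)\Big)|V|.
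\]
\end{proposition}

\begin{proof}
Let $R=2\sqrt{k+3\log L}$ and $\tau=R\sqrt\sigma$. For a standard Gaussian vector $\bg$, put $A=\{u:\bg\cdot\bx_u>\tau\}$. Then $\Pr[u,v\in A]=P(\rho_{uv})$, where $P(\rho)$ is the probability that two standard normal variables with correlation $\rho$ both exceed $\tau$. We have $P(-1)=0$ and $p\ge1/2-\tau$. Plackett's identity \cite{Pl} states that $P'(\rho)$ is the joint density at $(\tau,\tau)$:
\[
P'(\rho)=\frac{e^{-\tau^2/(1+\rho)}}{2\pi\sqrt{1-\rho^2}}\qquad(-1<\rho<1).
\]
In the interior of $J$ we have $1+\rho\le2\sigma\le\tau^2$, and so
\[
(\log P')'(\rho)=\frac1{1+\rho}\Big(\frac{\tau^2}{1+\rho}+\frac\rho{1-\rho}\Big)\ge0 .
\]
Hence $P$ is a profile. Integrating $P'$ over $J$ gives
\[
\theta\le e^{-R^2/2}\int_0^{2\sigma}\frac{dy}{2\pi\sqrt y}\le\sqrt\sigma\,L^{-6}.
\]
Set $\eps=2\sqrt{k\sigma}\,L^{-3}$. Since $\eps\ge2L\theta$, Lemma~\ref{Lem:delete} supplies the repairs for $k<|S|\le L$.

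For $|S|\le k$, place the vectors $\bx_u$, $u\in S$, in $\R^k$, preserving inner products. Take $\bg$ standard Gaussian in $\R^k$, and let $\bg'=\min(1,R/\|\bg\|)\,\bg$. Let $\nu_S$ be the law of
\[
\{u\in S:\bg'\cdot\bx_u>\tau\}.
\]
The law of $\bg'$ is invariant under orthogonal maps. So $\nu_S$ does not depend on the placement, and the family is consistent. For a critical pair we have $\|\bx_u+\bx_v\|\le2\sqrt\sigma$, whence $\bg'\cdot(\bx_u+\bx_v)\le2\tau$. Thus $\nu_S$ is supported on safe sets.

Using $\bg$ in place of $\bg'$ would give the law of $A\cap S$. The two choices can disagree on $u$ only if
\[
\|\bg\|>R\qquad\mbox{and}\qquad0<\frac{\bg}{\|\bg\|}\cdot\bx_u\le\sqrt\sigma .
\]
These events are independent. The first has probability at most $2^{k/2}e^{-R^2/4}\le L^{-3}$, because $\E\,e^{\|\bg\|^2/4}=2^{k/2}$. The second has probability at most $\sqrt{k\sigma}$, because a coordinate of a random unit vector in $\R^k$, $k\ge3$, has density at most $\sqrt k$. Hence $\nu_S$ is an $\eps$-repair. Proposition~\ref{Prop:correct} finishes the proof, as $L^2\eps\le2\sqrt\sigma$.
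\end{proof}

The square root is compensated by the fact that, away from the cube, $\sigma$ can be almost quadratically smaller. The following lemma is proved in Appendix~\ref{App:graph}.

\begin{lemma}\label{Lem:graph}
Let $m$ be sufficiently large and $m^{-2}\le\delta\le1/2$. There is a graph $G$ with at most $2(2m+1)^{m+4}2^{100m}$ vertices such that $\alpha(G)\le2\delta|V|$ and $G$ has a $\sigma$-representation with $\sigma=O(\log(1/\delta)/m)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Thm:large}]
We may assume that $n$ is large. Take the largest $m$ for which the size bound in Lemma~\ref{Lem:graph} is at most $n$, so that $m=\Theta(\log n/\log\log n)$. Apply the lemma with $\delta=\xi$, which is at least $m^{-2}$. The resulting graph has $\vc(G)\ge(1-2\xi)|V|$ and $(k+\log L)\sigma=O(\xi\log(1/\xi))$. Now use Proposition~\ref{Prop:sphere}.
\end{proof}

\section{An upper bound for solutions very close to $\ell_1$}

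If the distortion is $1+n^{-c}$, a typical large cut of the embedding is nearly independent. We show that the intersection of a constant number of such cuts contains an independent set of linear size.

\begin{proof}[Proof of Theorem~\ref{Thm:upper}]
Let $\delta=n^{-c}$ and $p_u=\|\bz_u\|^2=\bz_u\cdot\bv_0\in[0,1]$, so that $s=\sum_u(1-p_u)$. On an edge we have $1-p_u-p_v=\|\bv_0-\bz_u-\bz_v\|^2\ge0$. Hence $(1-p_u)_{u\in V}$ is a fractional vertex cover.

There is a minimum fractional cover with values in $\{0,1/2,1\}$ \cite{NT}. Let $V_0$, $U$, $V_1$ be the corresponding level sets. All neighbours of $V_0$ lie in $V_1$, so
\begin{equation}\label{NT}
s\ge|V_1|+|U|/2,\qquad\vc(G)\le|V_1|+|U|-\alpha(G[U]).
\end{equation}
Also, $V_1$ can be matched into $V_0$. Otherwise some $T\subseteq V_1$ has fewer than $|T|$ neighbours in $V_0$, and assigning $1/2$ to $T$ and to those neighbours gives a smaller fractional cover. It follows that $s\ge|V_1|+\sum_{u\in U}(1-p_u)$. If $\sum_{u\in U}p_u\le|U|/3$, this gives $\vc(G)\le3s/2$. So assume that $\sum_{u\in U}p_u>|U|/3$. By (\ref{NT}), it suffices to show that $\alpha(G[U])/|U|$ is at least a positive constant depending only on $c$.

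The distances $\|\bv_i-\bv_j\|^2/4$ on $\{0\}\cup U$ are at most $1$. Hence some $\ell_1$ metric exceeds each of them by an amount between $0$ and $\delta$. Write that metric as a combination of cuts, and represent each cut by the side $B$ not containing $0$. We obtain a finite measure $\mu$ on sets $B\subseteq U$ with
\[
\big|\mu[\{u,v\}]-\bz_u\cdot\bz_v\big|\le\delta\qquad\mbox{for all }u,v\in U.
\]
Put $f(B)=|B|/|U|$ and $\bar\bz=\frac1{|U|}\sum_{u\in U}\bz_u$. Since $\bar\bz\cdot\bv_0>1/3$, for large $n$ we have
\[
\int f\,d\mu\le2,\qquad\int f^2\,d\mu\ge\|\bar\bz\|^2-\delta\ge\frac1{10}.
\]
Sets with $f<1/40$ contribute at most $1/20$ to the second integral, so $\mu\{f\ge1/40\}\ge1/20$. Draw $B$ from $\mu$ conditioned on $f\ge1/40$. It contains a given edge with probability at most $20\delta$.

Intersect $j=\lceil2/c\rceil$ independent copies of $B$. By convexity, the expected size of the intersection is at least $40^{-j}|U|$. Its expected number of edges is at most $|U|^2(20\delta)^j\le20^j|U|/n$. Removing one endpoint of each such edge shows that $\alpha(G[U])\ge\frac12\,40^{-j}|U|$ for large $n$.
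\end{proof}

\section{Conclusion}

The bound $2-O(\sqrt{\log\log n/\log n})$ for the pentagonal inequalities holds for all $\ell_1$ inequalities of bounded support and for every fixed level of the Sherali--Adams SDP hierarchy, even together with all gap inequalities. We have not shown that its constant can be taken independent of $k$ and $L$. Our solutions are also only claimed to be positive semidefinite at degree two, so they give no bound for the sum-of-squares hierarchy; see \cite{KOTZ} for the power of that hierarchy on Frankl--R\"odl graphs. Finally, Theorems~\ref{Thm:large} and~\ref{Thm:upper} leave a factor of $\log\log n$ in the exponent of the distortion at which the gap drops below $2$.

\appendix
\section{Appendix}

\subsection{The gap inequalities}\label{App:gap}

We complete the proof of Proposition~\ref{Prop:correct}, keeping its notation. The minimum in (C3) is unchanged if we fix $x_0=1$. After substituting $\bv_u=\bv_0-2\bz_u$, it is therefore enough to prove that for all real $c$ and $(b_u)$,
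\[
Q(c,b)\ge(1+N)\min_{I\subseteq V}F(I)^2,\qquad\mbox{where }F(I)=c+\sum_{u\in I}b_u .
\]
If the minimum is zero, this is positive semidefiniteness. Otherwise, scale so that $\min|F|=1$ and $c=F(\emptyset)\ge1$. We must show that $Q(c,b)\ge1+N$.

Let $W=\{u:|b_u|\ge2\}$. The function $F$ takes no value in $(-1,1)$, and adding or removing a vertex outside $W$ changes it by less than $2$. Hence {\em the sign of $F(I)$ depends only on $I\cap W$}.

\medskip\noindent{\bf Case 1:} $|W|\le42$.

Regard $F$ as a function of the indicator variables $X_u$ of $I$. Once $I\cap W$ is fixed, $|F|$ is an affine function of the remaining variables with minimum at least $1$. So it equals a constant that is at least $1$, plus a nonnegative combination of the literals $X_u$ and $1-X_u$. Square this expression, multiply by the indicator of the chosen value of $I\cap W$, and sum over these values. This writes $F^2-1$ as a sum of nonnegative functions, each depending on at most $|W|+2\le k$ variables.

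By (C2), the moments of the distributions $\mu_S$ define a linear functional on multilinear polynomials of degree at most $k$. It is nonnegative on each of the functions just described. Its value on $F^2-1$ is $Q(c,b)/(1+N)-1$, which is therefore nonnegative.

\medskip
In the remaining cases we use (\ref{form}). Since $\E\,F(A)^2\ge1$, it suffices to show that
\[
\Delta=N(c^2-1)+2\beta cs+9\eps s^2+D\sum_ub_u^2
\]
is nonnegative. Note that $D\sum_ub_u^2\ge2\beta|W|$.

\medskip\noindent{\bf Case 2:} $|W|\ge100L$.

As $Nc^2+2\beta cs+\eps s^2\ge0$, we have $\Delta\ge-N+2\beta|W|\ge0$.

\medskip\noindent{\bf Case 3:} $|W|\ge43$ and $s\ge-43c$.

Here $\Delta\ge N(c^2-1)-86\beta c^2+86\beta=(N-86\beta)(c^2-1)\ge0$.

\medskip\noindent{\bf Case 4:} $|W|<100L$ and $s<-43c$.

Since $h(1)\le192\eps$ and $9\cdot43\ge2\cdot192$, we have $2h(1)cs+9\eps s^2\ge0$. Using $\beta=D+h(1)$, we get
\[
\Delta\ge N(c^2-1)+D\sum_u(2cb_u+b_u^2).
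\]
For $u\in W$ the summand is $F(\{u\})^2-c^2\ge-(c^2-1)$. Next let $I=\{u\notin W:b_u<0\}$. Then $F(I)$ has the sign of $F(\emptyset)$, so $F(I)\ge1$. The summands with $u\notin W$ therefore total at least
\[
2c\sum_{u\in I}b_u\ge-2c(c-1)\ge-2(c^2-1).
\]
Thus $\Delta\ge(c^2-1)\big(N-\beta(|W|+2)\big)\ge0$, because $N=200L\beta$. The four cases cover all possibilities, and (C3) follows. \qed

\subsection{Proof of Lemma~\ref{Lem:graph}}\label{App:graph}

We first discretize a sphere so that every large subset contains two nearly antipodal points. We then append coordinates that adjust the distance to one prescribed value.

\medskip\noindent{\bf Discretizing the sphere.}
Define $R>0$ by $R^2=\lfloor m^2/(8\log(5/\delta))\rfloor$. For large $m$ we have $1\le R\le m$. Let $\by\in\R^m$ have norm $R$. Round all its coordinates towards zero, and then switch them, one at a time, to being rounded away from zero. The squared norm starts at or below $R^2$, ends at or above $R^2$, and grows by at most $2R+1\le3m$ in each step. Take the last vector in this sequence whose squared norm is at most $R^2$. By Lagrange's four-square theorem we can append four integer coordinates that make the squared norm exactly $R^2$. This defines a measurable map $\by\mapsto\bx(\by)\in\Z^{m+4}$ with
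\[
\|\bx(\by)\|=R,\qquad\|\bx(\by)-(\by,0,0,0,0)\|\le2\sqrt m .
\]

The map takes at most $q=(2m+1)^{m+4}$ values. Let $\by$ be uniform on the sphere of radius $R$, and form a multiset $X$ containing each value $\bx$ with multiplicity $\lfloor2q\Pr[\bx(\by)=\bx]\rfloor$. Then $q\le|X|\le2q$.

We claim that every submultiset $X'$ with $|X'|\ge\delta|X|$ contains $\bx,\bx'$, possibly equal, with
\begin{equation}\label{near}
\|\bx+\bx'\|\le5\sqrt m .
\end{equation}
Indeed, the preimage $B$ of $X'$ on the sphere has measure at least $\delta/2$. If (\ref{near}) always fails, then $B$ and $-B$ are at distance at least $\sqrt m$. Fact~\ref{F:conc} then bounds the measure of $B$ by $2e^{-m^2/(8R^2)}\le2\delta/5$, a contradiction.

\medskip\noindent{\bf Making the distance exact.}
Let $M=100m$, and let $H$ be the set of vectors in $\{-1,1\}^M$ with coordinate sum zero. The graph $G$ has vertex set $X\times H$, whose size is within the stated bound. Distinct vertices $(\bx,\bw)$ and $(\bx',\bw')$ are adjacent when
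\[
4\|\bx+\bx'\|^2+\|\bw+\bw'\|^2=2M .
\]
The unit vectors $(2\bx,\bw)/\sqrt{4R^2+M}$ form a $\sigma$-representation with
\[
\sigma=\frac M{4R^2+M}=O\Big(\frac{\log(1/\delta)}m\Big),
\]
which is at most $1/100$ for large $m$.

Suppose that $I\subseteq X\times H$ has density at least $2\delta$. Then for at least a $\delta$ fraction of the elements $\bx\in X$, the fibre $\{\bw:(\bx,\bw)\in I\}$ has density at least $\delta$ in $H$. Among these elements choose $\bx,\bx'$ satisfying (\ref{near}). The number $4\|\bx+\bx'\|^2=8(R^2+\bx\cdot\bx')$ is a multiple of $8$ and is at most $M$. Hence
\[
l=\frac{2M-4\|\bx+\bx'\|^2}8
\]
is an integer in $[M/8,M/4]$. For large $m$ we have $\delta^2\ge m^{-4}>e^{-c_0M}$. Fact~\ref{F:cross} therefore gives $\bw$ and $\bw'$ in the two fibres that are both positive in exactly $l$ coordinates. These vectors are distinct, since $l<M/2$. They are also both negative in exactly $l$ coordinates, so $\|\bw+\bw'\|^2=8l$. Thus $(\bx,\bw)$ and $(\bx',\bw')$ are adjacent, and $I$ is not independent. \qed

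\end{document}
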